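\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\As}{A_\Omega^s}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Gm}{\varGamma}
\DeclareMathOperator{\divr}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}

\begin{document}

\title[Nonlocal elliptic problems with large exponent]{Nonexistence for nonlocal elliptic problems with large exponent in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation
\[
 \As u=u^p,\quad u>0\quad\text{in }\Omega,
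\]
with zero Dirichlet data, where $\Omega\subset\R^n$, $n\ge2$, is a smooth bounded domain and $\As$ is the spectral or the restricted fractional Laplacian. We prove that if $s<1/2$ there is no bounded solution for large $p$, \emph{whatever the geometry and the topology of $\Omega$}. The statement is false for every $s\ge1/2$. We also show that, for $s<1/2$ and $p$ above $(1+2s)/(1-2s)$, all nontrivial bounded solutions in any smooth domain obey two-sided a priori energy bounds.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is concerned with the solvability of the problem
\begin{equation}\label{problem}
\left\{
\begin{aligned}
 \As u&=u^p,\quad u>0 &&\text{in }\Omega,\\
 u&=0 &&\text{on }\Sigma,
\end{aligned}
\right.
\end{equation}
when $p$ exceeds the critical exponent $p^*=(n+2s)/(n-2s)$. Here $n\ge2$, $s\in(0,1)$, and $\Omega\subset\R^n$ is a smooth bounded domain, that is, an open and connected set. The operator $\As$ and the set $\Sigma$ are described below. By a solution we always mean a \emph{bounded} weak solution.

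For the Laplacian, $s=1$, the answer depends on the shape of the domain. There is no solution for $p\ge p^*$ if $\Omega$ is star-shaped \cite{Po}, while an annulus carries a solution for every $p>1$ \cite{KW}. Bahri and Coron \cite{BC} proved that nontrivial $\mathbb Z_2$-homology gives a solution at $p=p^*$. A question of Rabinowitz, recorded by Brezis \cite{Br}, asks what remains of this for $p>p^*$. Passaseo \cite{Pa1,Pa2} found thin tori without solutions for $p\ge(n+1)/(n-3)$, $n\geq4$. In the other direction, del Pino, Felmer and Musso \cite{dPFM} constructed bubbling solutions for $p$ slightly above $p^*$. Solutions far from the critical exponent were obtained in domains with small holes by del Pino and Wei \cite{dPW}, and in other perturbed domains by Molle and Passaseo \cite{MP}.

Near $p^*$ the nonlocal theory follows the classical one. Nonexistence in star-shaped domains is proved in \cite{Ta,BCPS,FW,RS1}, and existence at $p^*$ in domains with topology in \cite{SSS,ACH}. Slightly subcritical solutions are analysed in \cite{CKL,CK,DIS}. D\'avila, L\'opez R\'ios and Sire \cite{DLS} built bubbling solutions on both sides of $p^*$ for the two operators considered here. In particular, they showed that \eqref{problem} is solvable for slightly supercritical $p$ in domains with a small hole. Much less is known for larger $p$. The exterior of a ball is studied in \cite{ALW}, and Djitte, Fall and Weth \cite{DFW} proved nonexistence in certain domains that are not star-shaped. As far as we know, every nonexistence theorem for \eqref{problem}, local or nonlocal, restricts the shape of $\Omega$.

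We show that for $s<1/2$ no such restriction is needed. The solutions created by holes, handles or any other feature of the domain all disappear when $p$ is large. The result covers both of the following operators.

\subsubsection*{The spectral fractional Laplacian}
Here $\As=(-\Delta_\Omega)^s$ is the $s$-th power of the Dirichlet Laplacian of $\Omega$, and $\Sigma=\partial\Omega$.

\subsubsection*{The restricted fractional Laplacian}
Here $\As$ is the Fourier multiplier $(-\Delta)^s$, of symbol $|\zeta|^{2s}$, acting on functions that vanish on $\Sigma=\R^n\setminus\Omega$.

\medskip

Unless otherwise stated, $\As$ is either of the two. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $0<s<1/2$ and let $\Omega\subset\R^n$ be any smooth bounded domain. There exists $p_0=p_0(s,\Omega)$ such that problem \eqref{problem} has no solution for $p>p_0$.
\end{theorem}

The proof begins with an a priori estimate, which also holds for sign-changing solutions of
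\begin{equation}\label{signed}
 \As u=|u|^{p-1}u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\Sigma .
\end{equation}
It applies as soon as $p$ is supercritical in dimension one.

\begin{theorem}\label{thm:bounds}
Let $0<s<1/2$ and $p_1>(1+2s)/(1-2s)$, and let $\Omega$ be any smooth bounded domain. There exists $C=C(s,p_1,\Omega)$ such that, for all $p\ge p_1$, every solution $u\not\equiv0$ of \eqref{signed} satisfies
\[
 \int_\Omega|u|\ge\frac1C\qquad\text{and}\qquad \int_\Omega u\,\As u=\int_\Omega|u|^{p+1}\le C .
\]
\end{theorem}

Thus, in this range, no family of solutions can tend weakly to zero. This excludes solutions that consist only of bubbles, whether these concentrate at points or along sets of higher dimension.

\subsubsection*{Thin domains}
The same estimate yields the nonlocal counterpart of Passaseo's theorem, for all $s\in(0,1)$.

\begin{theorem}\label{thm:tubes}
Let $M\subset\R^n$ be a smooth compact connected submanifold without boundary, of codimension $k$ with $2s<k\le n-1$, and let $p_1>(k+2s)/(k-2s)$. If $\eta>0$ is small and $\Omega=\{x:\dist(x,M)<\eta\}$, then for all $p\ge p_1$ the only solution of \eqref{signed} is $u\equiv0$.
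\end{theorem}

\subsubsection*{Sharpness}
The next theorem shows that the hypotheses above cannot be relaxed. Its first part is a standard consequence of symmetry, included for completeness.

\begin{theorem}\label{thm:existence}
Let $s\in(0,1)$ and $p>1$.
\begin{enumerate}
\item[(i)] Let $1\le k\le n-1$ and write $x=(x',x'')\in\R^{n-k+1}\times\R^{k-1}$. Suppose that $\Omega$ is invariant under orthogonal transformations of $x'$, and that $x'\ne0$ on $\overline\Omega$. If $(p-1)/(p+1)<2s/k$, then \eqref{problem} has a solution.
\item[(ii)] For the restricted fractional Laplacian there is a smooth bounded domain, depending on $p$, in which \eqref{problem} has a solution.
\end{enumerate}
\end{theorem}

By (i) with $k=1$, an annulus carries a solution for every $p>1$ when $s\ge1/2$. Hence \emph{the conclusion of Theorem~\ref{thm:main} holds for all smooth bounded domains if and only if $s<1/2$}. Part (i) also shows that the exponent in Theorem~\ref{thm:tubes} cannot be lowered. By (ii), for the restricted operator the number $p_0$ cannot be chosen independently of $\Omega$. Our argument gives no explicit value of $p_0$, and we do not know whether Theorem~\ref{thm:main} extends to sign-changing solutions.

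Let us describe the proof of Theorem~\ref{thm:main}. Suppose that solutions exist for a sequence $p\to\infty$. By Theorem~\ref{thm:bounds}, the measures $u^{p+1}\di x$ converge to a measure $\nu$ that does not vanish in $\Omega$. Moving planes produce an open subset of $\Omega$ that $\nu$ does not charge, so some ball touches the support of $\nu$ at an interior point. Near that point we estimate in two ways the potential that $u^p$ creates within a small distance $h$. It is at least of order $h^{2s}$, because $u$ is close to its limiting maximum $1$ there and the operator feels the exterior of $\Omega$. On average it is at most of order $h$, by a balance of forces with an exponential weight. These two bounds are incompatible when $2s<1$.

Several tools have classical origins. Pohozaev identities with general vector fields were used in \cite{Pa1,Sc} for $s=1$ and in \cite{DFW} for the restricted operator. Our one-sided variations are close to the dilation argument of \cite{RS2}. The weights are modelled on those of Carleman estimates, see \cite{FI}. The use of moving planes near the boundary goes back to \cite{dFLN}. Theorem~\ref{thm:existence}(ii) rests on the homogenization phenomenon of \cite{CM}, whose fractional version is studied in \cite{CaMe,Fo}.

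The paper is organized as follows. Section~2 collects the facts we need about the two operators. In Section~3 we prove a Pohozaev inequality and construct a vector field to which it applies in any domain. Section~4 introduces the limit measure, and Section~5 contains the weighted estimate. Theorems~\ref{thm:main}, \ref{thm:tubes} and \ref{thm:existence}(i) are proved in Section~6, and Theorem~\ref{thm:existence}(ii) in Section~7.

\section{Preliminary results}

We write $\gamma=n-2s$, $a=1-2s$ and $d(x)=\dist(x,\partial\Omega)$. Functions on $\Omega$ are extended by zero, and $\|\cdot\|_q$ is the norm of $L^q(\R^n)$. The letters $x,z$ denote points of $\R^n$, and $y>0$ is the extension variable.

We use the extension method of \cite{CS}; see \cite{CT,CDDS} for the spectral operator. Let $\mathcal D^s$ be the completion of $C_0^\infty(\overline{\R^{n+1}_+})$ in the norm
\[
 \|U\|^2=\langle U,U\rangle=\kappa\int_{\R^{n+1}_+}y^{a}|\nabla U|^2 .
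\]
With the usual choice of $\kappa=\kappa(s)$, the trace $u=U(\cdot,0)$ satisfies
\begin{equation}\label{trace}
 c\,\|u\|_{2n/\gamma}^2\le\int_{\R^n}|\zeta|^{2s}|\hat u|^2\di\zeta\le\|U\|^2 .
\end{equation}
In the spectral case, let $\X$ be the subspace of those $U$ that vanish outside $\Omega\times(0,\infty)$. In the restricted case, let $\X$ be the subspace of those $U$ whose trace vanishes outside $\Omega$. The space $\Hs$ of traces of $\X$ is the form domain of $\As$, and it embeds compactly in $L^2$.

Every $u\in\Hs$ has an extension $U\in\X$ of least norm, and $\|U\|^2=\int u\,\As u$. It is given by a Poisson integral or by an eigenfunction expansion, from which
\begin{equation}\label{slices}
 \|U(\cdot,y)\|_2\le\|u\|_2\quad\text{for all }y>0 .
\end{equation}
Also $U\ge0$ if $u\ge0$. A solution of \eqref{signed} is a function $u\in\Hs\cap L^\infty$ such that
\begin{equation}\label{weak}
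 \langle U,W\rangle=\int_\Omega|u|^{p-1}u\,W(\cdot,0)\quad\text{for all }W\in\X .
\end{equation}
Solutions are continuous in $\R^n$, and positive solutions are smooth in $\Omega$; see \cite{RS3,CaSt}.

Let $\Gm(x)=a_{n,s}|x|^{-\gamma}$ be the fundamental solution of $(-\Delta)^s$. Let $G$ be the Green function of $\As$, and $H(x,z)=\Gm(x-z)-G(x,z)$ its regular part. We use the same letters for the integral operators on $\Omega$, so that a solution satisfies $u=G(|u|^{p-1}u)$. We have
\begin{equation}\label{green}
 0<G(x,z)\le\Gm(x-z),\qquad G(x,z)\le C\,d(x)^s|x-z|^{s-n}.
\end{equation}
For the restricted operator see \cite{Ku,ChS}. The spectral Green function lies below the restricted one \cite{SV}. Moreover, for every compact $K\subset\Omega$,
\begin{equation}\label{regular}
 0\le H(x,z)\le C_K,\qquad|\nabla_xH(x,z)|\le C_K\qquad\text{for }x\in K,\ z\in\Omega .
\end{equation}
Indeed, the extension of $H(\cdot,z)$ solves $\divr(y^a\nabla\,\cdot\,)=0$ with zero Neumann data on $\Omega$. It is bounded by $a_{n,s}|(x-z,y)|^{-\gamma}$ and, by the maximum principle, by $a_{n,s}d(z)^{-\gamma}$. Hence it is bounded near $K\times\{0\}$ uniformly in $z$, and the interior estimates for horizontal derivatives \cite{CaSi} apply.

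The first lemma measures the effect of the exterior of $\Omega$ at scale $h$.

\begin{lemma}\label{lem:mean}
Let $s<1/2$. There is $c_1=c_1(s,\Omega)>0$ with the following property. If $u$ solves \eqref{problem} and $\overline{B_h(x)}\subset\Omega$, then
\[
 \int_{B_h(x)}\Gm(x-z)\,u(z)^p\di z\ \ge\ u(x)-1+c_1h^{2s}-C_h\|(u-1)_+\|_2 ,
\]
where $C_h$ depends only on $n$, $s$ and $h$.
\end{lemma}

\begin{proof}
First, $(-\Delta)^su\le u^p$ in $\Omega$ in the sense of distributions. Equality holds in the restricted case. In the spectral case, let $0\le\phi\in C_0^\infty(\Omega)$. Since $e^{t\Delta_\Omega}\phi\le e^{t\Delta}\phi$ and $u\ge0$, the semigroup formula for fractional powers gives, with $c_s>0$,
\[
 \int u\,(-\Delta)^s\phi=c_s\int_0^\infty\!\!\int u\,(\phi-e^{t\Delta}\phi)\frac{\di t}{t^{1+s}}
 \le\int u\,(-\Delta_\Omega)^s\phi=\int u^p\phi .
\]

Let
\[
 P_h(z)=c_{n,s}\,h^{2s}(|z|^2-h^2)^{-s}|z|^{-n}\,\mathbf 1_{\{|z|>h\}}
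\]
be the Poisson kernel of $B_h(0)$ at its centre, which is a probability density. The function $G_h=\Gm-P_h*\Gm$ vanishes outside $B_h(0)$ and satisfies $0\le G_h\le\Gm$ and $(-\Delta)^sG_h=\delta_0-P_h$; see \cite[Ch.~I]{La}. Testing the above inequality with mollifications of $G_h(\cdot-x)$, we obtain
\[
 u(x)-P_h*u(x)\le\int_{B_h(x)}\Gm(x-z)u(z)^p\di z .
\]
Now $u\le\mathbf 1_\Omega+(u-1)_+$, and $P_h\in L^2$ because $2s<1$. Finally, $P_h$ has mass at least $c_1h^{2s}$ in $\{|z|>\operatorname{diam}\Omega\}$. Therefore
\[
 P_h*u(x)\le1-c_1h^{2s}+\|P_h\|_2\,\|(u-1)_+\|_2 .\qedhere
\]
\end{proof}

The second lemma says that, for $s<1/2$, a single direction already controls the whole Riesz energy.

\begin{lemma}\label{lem:fourier}
For every unit vector $e$ and every bounded function $g$ with compact support,
\[
 \gamma\iint g(x)g(z)\,\Gm(x-z)\frac{(e\cdot(x-z))^2}{|x-z|^2}\ \ge\ (1-2s)\iint g(x)g(z)\,\Gm(x-z).
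\]
\end{lemma}

\begin{proof}
Convolution with $\Gm$ has symbol $|\zeta|^{-2s}$. The kernel on the left is $-(e\cdot x)\,\partial_e\Gm(x)$, evaluated at $x-z$. Its symbol is
\[
 \partial_e\big((e\cdot\zeta)|\zeta|^{-2s}\big)=|\zeta|^{-2s}\Big(1-2s\frac{(e\cdot\zeta)^2}{|\zeta|^2}\Big)\ge(1-2s)|\zeta|^{-2s}.
\]
The claim follows from Plancherel's theorem.
\end{proof}

\section{A Pohozaev inequality and the energy bounds}

The inequality of this section is valid for all $s\in(0,1)$. It contains a lower order term, and in exchange it asks much less of the vector field than the usual Pohozaev argument.

\begin{proposition}\label{prop:poh}
Let $p_1>1$, let $\K\subset\R^n$ be compact, and let $X\in C_0^\infty(\R^n;\R^n)$ and $b\in C_0^\infty(\R^n)$ satisfy on $\K$
\begin{equation}\label{field}
 DX\,v\cdot v\le b\,|v|^2\ \text{ for all }v\in\R^n,\qquad\divr X\ge0,\qquad\frac{p_1-1}{p_1+1}\divr X>2s\,b .
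\end{equation}
There is $C=C(s,p_1,\K,X,b)$ with the following property. Let $\Omega\subset\K$ be a smooth domain such that $X$ points strictly outwards along $\partial\Omega$. Then, for all $p\ge p_1$, every solution of \eqref{signed} satisfies
\[
 \|U\|\le C\|u\|_2 .
\]
\end{proposition}

\begin{proof}
Let $F(t)=|t|^{p+1}/(p+1)$, and set $J(W)=\frac12\|W\|^2-\int F(W(\cdot,0))$ for $W\in\X$ with bounded trace. Consider the vector field
\[
 Z(x,y)=\Big(X(x),\ b(x)\frac{y}{1+y}\Big)\quad\text{on }\overline{\R^{n+1}_+}.
\]
Let $\Phi_t$ be the flow of $Z$ and $\phi_t$ that of $X$. For $t\ge0$, $\phi_t$ maps $\R^n\setminus\Omega$ into itself. Hence $U_t=U\circ\Phi_t$ belongs to $\X$, for both operators. Its trace is $u_t=u\circ\phi_t$.

\emph{Step 1: a one-sided variation.} By \eqref{weak} and the boundedness of $u$,
\[
 J(U_t)-J(U)\ge\tfrac12\|U_t-U\|^2-C_u\|u_t-u\|_2^2 ,
\]
where $C_u$ may depend on $u$ and $p$. For each $\delta>0$ we have $1\le\delta|\zeta|^{2s}+C_\delta(1+|\zeta|^2)^{-1}$. By \eqref{trace}, the right-hand side above is therefore at least $-C_u'\|u_t-u\|^2_{H^{-1}(\R^n)}$. For $\psi\in H^1(\R^n)$ and $0\le t\le1$,
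\[
 \Big|\int(u_t-u)\psi\Big|=\Big|\int u\,\big(\psi\circ\phi_{-t}\,\det D\phi_{-t}-\psi\big)\Big|\le Ct\,\|u\|_2\|\psi\|_{H^1}.
\]
So $J(U_t)-J(U)\ge-O(t^2)$, and the right derivative of $J(U_t)$ at $t=0$ is nonnegative. We compute this derivative by changing variables, which is legitimate since $DZ$ and $Z_{n+1}/y$ are bounded. The result is
\begin{equation}\label{onesided}
 \kappa\int y^a\Big[\frac12\Big(\divr Z+\frac{aZ_{n+1}}{y}\Big)|\nabla U|^2-DZ\,\nabla U\cdot\nabla U\Big]
 \le\frac1{p+1}\int|u|^{p+1}\divr X .
\end{equation}

\emph{Step 2: elimination of the nonlinear term.} We take $W=(1-y)_+(\divr X)\,U$ in \eqref{weak}. By \eqref{slices},
\[
 \int|u|^{p+1}\divr X\le\kappa\int y^a(1-y)_+(\divr X)|\nabla U|^2+C\|u\|_2\|U\| .
\]
Together with \eqref{onesided}, this gives
\begin{equation}\label{form}
 \kappa\int y^a\,\mathcal M\,\nabla U\cdot\nabla U\le C\|u\|_2\|U\|,
\end{equation}
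where
\[
 \mathcal M=\Big[\frac12\Big(\divr Z+\frac{aZ_{n+1}}y\Big)-\frac{(1-y)_+\divr X}{p+1}\Big]I-DZ .
\]
These matrices are bounded and equicontinuous in $(x,y)$, uniformly in $p$. At $y=0$ the matrix $DZ$ is block diagonal, with blocks $DX$ and $b$, and
\[
 \divr Z+aZ_{n+1}/y=\divr X+(2-2s)b .
\]
By \eqref{field}, as quadratic forms on $\K\times\{0\}$,
\[
 \mathcal M\ \ge\ \Big(\frac{p-1}{2(p+1)}\divr X-s\,b\Big)I\ \ge\ 2c_0I ,
\]
with $c_0>0$ independent of $p\ge p_1$.

\emph{Step 3: the region away from $\K\times\{0\}$.} Choose $\delta\in(0,1)$ such that $\mathcal M\ge c_0I$ within distance $\delta$ of $\K\times\{0\}$. Let
\[
 \theta=\min\{1,\ \delta^{-1}\dist(\cdot,\K\times\{0\})\}.
\]
Then $\mathcal M\ge(c_0-C\theta^2)I$ everywhere. The function $\theta^2U\in\X$ has zero trace, so $\langle U,\theta^2U\rangle=0$. Since $\nabla\theta=0$ for $y>1$, \eqref{slices} yields
\[
 \int y^a\theta^2|\nabla U|^2\le4\int y^a|\nabla\theta|^2U^2\le C\|u\|_2^2 .
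\]
Now \eqref{form} gives $c_0\|U\|^2\le C\|u\|_2\|U\|+C\|u\|_2^2$, and the proposition follows.
\end{proof}

For $X=\nabla\psi$, condition \eqref{field} essentially asks that $\Delta\psi>\tau\lambda_{\max}(D^2\psi)$, where $\tau=2s(p_1+1)/(p_1-1)$ and $\lambda_{\max}$ is the largest eigenvalue. When $\tau<1$ this inequality is uniformly elliptic, and it can be solved in every domain.

\begin{lemma}\label{lem:weight}
Let $\tau\in(0,1)$ and let $\Omega$ be a smooth bounded domain. There is $\psi\in C^\infty(\overline\Omega)$ with positive outer normal derivative on $\partial\Omega$ and such that
\[
 \Delta\psi>\tau\lambda_{\max}(D^2\psi)>0\quad\text{in }\overline\Omega .
\]
\end{lemma}

\begin{proof}
For a symmetric matrix $N$ put $\mathcal F(N)=\tr N-\tau\lambda_{\max}(N)$. This function is continuous, positively homogeneous and superadditive, and $\mathcal F(v\otimes v)=(1-\tau)|v|^2$. Note that $\mathcal F(N)>0$ forces $\lambda_{\max}(N)>0$.

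Let $\varphi$ solve $\Delta\varphi=1$ in $\Omega$, with $\varphi=0$ on $\partial\Omega$. Its outer normal derivative is positive by Hopf's lemma. After adding a small linear function, we may assume by Sard's theorem that $\varphi$ has finitely many critical points, all in $\Omega$.

At a critical point $x_i$ there is a unit vector $e$ with $D^2\varphi(x_i)e\cdot e>0$. Let $\Theta_t$ be the flow of $\chi(x)(e\cdot(x-x_i))\,e$. Here $\chi$ is a cutoff function equal to $1$ near $x_i$, supported in a small ball of $\Omega$ containing no other critical point. Then $\varphi\circ\Theta_t$ has the same critical points as $\varphi$, and
\[
 \exp(-2t)\,D^2(\varphi\circ\Theta_t)(x_i)\to\big(D^2\varphi(x_i)e\cdot e\big)\,e\otimes e\quad\text{as }t\to\infty .
\]
Making this change at each $x_i$ with $t$ large, we obtain a function, again called $\varphi$, with $\mathcal F(D^2\varphi)>0$ at all its critical points. It is unchanged near $\partial\Omega$.

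Finally let $\psi=\exp(m\varphi)$. Then
\[
 \mathcal F(D^2\psi)\ge m\psi\,\big(\mathcal F(D^2\varphi)+m(1-\tau)|\nabla\varphi|^2\big),
\]
which is positive on $\overline\Omega$ if $m$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounds}]
The hypothesis on $p_1$ means that $\tau=2s(p_1+1)/(p_1-1)<1$. Take $\psi$ from Lemma~\ref{lem:weight}. Let $X$ be a smooth compactly supported extension of $\nabla\psi$. Choose $b\in C_0^\infty(\R^n)$ with
\[
 \lambda_{\max}(D^2\psi)<b<\Delta\psi/\tau\quad\text{on }\overline\Omega .
\]
Proposition~\ref{prop:poh}, with $\K=\overline\Omega$, gives $\|U\|\le C\|u\|_2$. Interpolating $L^2$ between $L^1$ and $L^{2n/\gamma}$ and using \eqref{trace}, we deduce that
\begin{equation}\label{reverse}
 E:=\int|u|^{p+1}=\|U\|^2\le C\|u\|_1^2 .
\end{equation}
All constants here are independent of $p\ge p_1$.

By H\"older's inequality $\|u\|_1\le CE^{1/(p+1)}$, so $E^{(p-1)/(p+1)}\le C$. By \eqref{green},
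\[
 \|u\|_1\le C\int|u|^p\le CE^{p/(p+1)},
\]
so $E^{(p-1)/(p+1)}\ge1/C$. Hence $E$ is bounded above and below by positive constants. The lower bound for $\|u\|_1$ follows from \eqref{reverse}.
\end{proof}

\section{The limit measure}

In this section and the next we assume that $s<1/2$, and that \eqref{problem} has solutions $u_j$ for a sequence of exponents $p_j\to\infty$. We put $f_j=u_j^{p_j}$. By Theorem~\ref{thm:bounds}, for large $j$,
\begin{equation}\label{bounds}
 \int u_j\ge\frac1C,\qquad\int f_j+\int f_ju_j\le C .
\end{equation}
For each $\delta>0$ we have $\int(u_j-1)_+^2\le\delta^2|\Omega|+C(1+\delta)^{1-p_j}$. Hence
\begin{equation}\label{belowone}
 \|(u_j-1)_+\|_2\to0 .
\end{equation}
Passing to a subsequence, we may assume that
\[
 f_ju_j\di x\rightharpoonup\nu\quad\text{weakly as measures on }\overline\Omega .
\]
By considering separately $u_j\ge1/2$ and $u_j<1/2$, we also get
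\begin{equation}\label{mass}
 f_j(1+u_j)\le3f_ju_j+2^{1-p_j}.
\end{equation}

We shall see that the support of $\nu$ meets $\Omega$ but does not fill it. We need the method of moving planes at one boundary point only. Let $x^*$ be a point of $\overline\Omega$ at maximal distance $R_0$ from the origin. The outer unit normal $\mathbf n$ satisfies $\mathbf n(x^*)=e_0:=x^*/R_0$.

\begin{lemma}\label{lem:planes}
There are $r,\delta>0$, depending only on $\Omega$, with the following property. If $x\in\Omega\cap B_r(x^*)$, $|e|=1$, $|e-e_0|\le r$ and $0<t<\delta$, then $x-te\in\Omega$, and every solution of \eqref{problem} satisfies $u(x-te)\ge u(x)$.
\end{lemma}

\begin{proof}
Choose $\delta>0$ so small that $\mathbf n(z)\cdot e>0$ whenever $z\in\partial\Omega$, $|e-e_0|\le\delta$ and $z\cdot e\ge R_0-4\delta$. This is possible because such points $z$ tend to $x^*$ as $\delta\to0$. Fix such a unit vector $e$.

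For $R_0-2\delta<\lambda<R_0$, let $\Omega_\lambda=\Omega\cap\{x\cdot e>\lambda\}$, and denote reflection in the plane $\{x\cdot e=\lambda\}$ by a superscript $\lambda$. If $x\in\overline\Omega$ and $x\cdot e>\lambda$, then $x^\lambda\in\Omega$. Indeed, the segment from $x$ to $x^\lambda$ stays in $\{z\cdot e>R_0-4\delta\}$, and it could leave $\Omega$ only at a point where $\mathbf n\cdot e\le0$.

Let $W_\lambda=(U-U^\lambda)_+\mathbf 1_{\{x\cdot e>\lambda\}}$, with trace $w_\lambda$. Since $U\ge0$, both $W_\lambda$ and its reflection belong to $\X$, and $w_\lambda$ vanishes outside $\Omega_\lambda$. We use their difference in \eqref{weak} and apply \eqref{trace}:
\[
 \|W_\lambda\|^2=\int\big(u^p-(u^\lambda)^p\big)w_\lambda\le C_u\int w_\lambda^2\le C_u'\,|\{w_\lambda>0\}|^{2s/n}\|W_\lambda\|^2 .
\]
Thus $W_\lambda=0$ whenever $|\{w_\lambda>0\}|$ is small, in particular for $\lambda$ close to $R_0$.

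Suppose now that $W_\lambda=0$. Then $U^\lambda-U\ge0$ solves $\divr(y^a\nabla\,\cdot\,)=0$ in $\Omega_\lambda\times(0,\infty)$, with nonnegative Neumann data on $\Omega_\lambda$. The closure of each component of $\Omega_\lambda$ contains a point $x\in\partial\Omega$ with $x\cdot e>\lambda$, and there $u(x)=0<u(x^\lambda)$. By the strong maximum principle \cite{FKS,CaSi}, $u^\lambda>u$ in $\Omega_\lambda$. By continuity, $|\{w_{\lambda'}>0\}|$ is small for $\lambda'$ near $\lambda$, so that $W_{\lambda'}=0$. The set of $\lambda$ with $W_\lambda=0$ is therefore nonempty, open and closed in $(R_0-2\delta,R_0)$, and so it is the whole interval.

Finally take $r\le\delta$ so small that $x\cdot e>R_0-\delta$ for $x\in B_r(x^*)$ and $|e-e_0|\le r$, and use $\lambda=x\cdot e-t/2$.
\end{proof}

\begin{proposition}\label{prop:support}
The set $\Omega\cap\supp\nu$ is neither empty nor equal to $\Omega$.
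\end{proposition}

\begin{proof}
By \eqref{green} we have $G1\le Cd^s$. So \eqref{bounds} and \eqref{mass} give
\[
 \frac1C\le\int u_j=\int f_j\,G1\le C\int d^sf_ju_j+o(1)\to C\int d^s\di\nu .
\]
Hence $\nu(\Omega)>0$.

Next let $x\in\Omega\cap B_r(x^*)$. By Lemma~\ref{lem:planes}, $f_j\ge f_j(x)$ on a subset of $\Omega$ of fixed positive measure. Since $\int f_j\le C$, it follows that $f_j\le C$ in $\Omega\cap B_r(x^*)$. For $x\in\Omega\cap B_{r/2}(x^*)$ we then obtain from \eqref{green}
\[
 u_j(x)\le Cd(x)^s\Big(\int_{B_r(x^*)}|x-z|^{s-n}\di z+r^{s-n}\int f_j\Big)\le Cd(x)^s .
\]
Therefore $u_j\le1/2$ in a fixed neighbourhood of $x^*$, and $\nu$ vanishes there.
\end{proof}

\section{The weighted estimate}

We now show that the support of $\nu$ cannot be touched by a ball inside $\Omega$. The starting point is a balance of forces, written in terms of the density $f=u^p$ instead of $u$.

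\begin{lemma}\label{lem:virial}
Let $u$ solve \eqref{problem}, let $f=u^p$, and let $X\in C_0^\infty(\Omega;\R^n)$. Then
\begin{multline*}
 \frac\gamma2\iint f(x)f(z)\,\Gm(x-z)\,\frac{(X(x)-X(z))\cdot(x-z)}{|x-z|^2}\\
 =\frac1{p+1}\int fu\,\divr X-\int f\,X\cdot\nabla(Hf).
\end{multline*}
\end{lemma}

\begin{proof}
Let $\phi_t$ be the flow of $X$, and let $f_t$ be the density of the image of $f\di x$ under $\phi_t$. Since $f$ is smooth in $\Omega$, we have $f_t=f-t\divr(fX)+O(t^2)$ uniformly. We differentiate at $t=0$ the identity
\[
 \iint f(x)f(z)\,\Gm(\phi_t(x)-\phi_t(z))=\iint f_t(x)f_t(z)\,\Gm(x-z).
\]
On the left the $t$-derivative of the kernel is bounded by $C\Gm(x-z)$, so dominated convergence applies. We get
\[
 -\gamma\iint f(x)f(z)\,\Gm(x-z)\frac{(X(x)-X(z))\cdot(x-z)}{|x-z|^2}=2\int fX\cdot\nabla(\Gm*f).
\]
It remains to write $\Gm*f=u+Hf$ and $f\nabla u=\nabla(u^{p+1})/(p+1)$, and to integrate by parts.
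\end{proof}

\begin{proposition}\label{prop:touch}
There is no ball $B_R(x_0)$ such that $\overline{B_R(x_0)}\cap\supp\nu$ consists of a single point $\xi\in\Omega\cap\partial B_R(x_0)$.
\end{proposition}

\begin{proof}
Suppose that such a ball exists, and let
\[
 \varphi(x)=\frac{R^2-|x-x_0|^2}{2R},\qquad e=\nabla\varphi(\xi).
\]
Then $|e|=1$, $\varphi(\xi)=0$, and $\varphi<0$ on $\supp\nu\setminus\{\xi\}$. In this proof $B_t$ stands for $B_t(\xi)$. Fix $\rho>0$ with
\[
 \overline{B_{2\rho}}\subset\Omega,\qquad\frac\rho R\le\frac{1-2s}{4\gamma}.
\]
In particular $|\nabla\varphi|\le2$ in $B_{2\rho}$. Fix also $\chi\in C_0^\infty(B_{2\rho})$ with $0\le\chi\le1$ and $\chi=1$ in $B_\rho$. For $0<h<\rho/2$ we define
\[
 w=\exp(\varphi/h),\qquad\omega=h\chi w,\qquad X=\omega\nabla\varphi,\qquad g_j=f_j\sqrt w\,\mathbf 1_{B_\rho},
\]
and
\[
 I_j=\iint g_j(x)g_j(z)\,\Gm(x-z).
\]
Below, $c$ and $C$ are positive constants independent of $h$ and $j$, and $o(1)$ refers to $j\to\infty$ with $h$ fixed.

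\emph{Step 1: a pointwise inequality.} Since $\varphi$ is quadratic,
\[
 \nabla\varphi(x)\cdot(x-z)=\varphi(x)-\varphi(z)-\frac{|x-z|^2}{2R}.
\]
Adding this to the same identity with $x$ and $z$ exchanged, with weights $\omega(x)$ and $\omega(z)$, we find
\[
 (X(x)-X(z))\cdot(x-z)=(\omega(x)-\omega(z))(\varphi(x)-\varphi(z))-\frac{\omega(x)+\omega(z)}{2R}|x-z|^2 .
\]
Let $x,z\in\Omega$, and assume by symmetry that $\varphi(x)\ge\varphi(z)$. We split
\[
 \omega(x)-\omega(z)=h\chi(x)\,(w(x)-w(z))+h\,(\chi(x)-\chi(z))\,w(z).
\]
The first term is nonnegative. If $x,z\in B_\rho$, it is at least $(\varphi(x)-\varphi(z))\sqrt{w(x)w(z)}$, because $\sinh t\ge t$ for $t\ge0$. The second term is nonnegative unless $z\in B_{2\rho}$, and it is always at least $-Ch\,w(z)|x-z|$. Writing $\tilde w=w\mathbf 1_{B_{2\rho}}$, we conclude that for all $x,z\in\Omega$
\begin{multline}\label{pointwise}
 (X(x)-X(z))\cdot(x-z)\ge\mathbf 1_{B_\rho}(x)\mathbf 1_{B_\rho}(z)\sqrt{w(x)w(z)}\,(\varphi(x)-\varphi(z))^2\\
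 -Ch\,(\tilde w(x)+\tilde w(z))\,|x-z|^2 .
\end{multline}

\emph{Step 2: upper bound for $I_j$.} We insert \eqref{pointwise} in Lemma~\ref{lem:virial}. By \eqref{regular} and \eqref{bounds}, in $B_{2\rho}$ we have
\[
 |\nabla Hf_j|\le C,\qquad\Gm*f_j=u_j+Hf_j\le u_j+C .
\]
Moreover $|X|\le2h\tilde w$, and the term containing the factor $1/(p_j+1)$ is $o(1)$. Hence
\begin{equation}\label{upper0}
 \iint g_j(x)g_j(z)\,\Gm(x-z)\frac{(\varphi(x)-\varphi(z))^2}{|x-z|^2}\le Ch\int\tilde w\,f_j(1+u_j)+o(1).
\end{equation}
For $x,z\in B_\rho$ we have $\varphi(x)-\varphi(z)=\nabla\varphi(\frac{x+z}2)\cdot(x-z)$, and $|\nabla\varphi(\frac{x+z}2)-e|\le\rho/R$. So
\[
 (\varphi(x)-\varphi(z))^2\ge(e\cdot(x-z))^2-\frac{2\rho}R|x-z|^2 .
\]
Since $g_j\ge0$, Lemma~\ref{lem:fourier} and the choice of $\rho$ show that the left-hand side of \eqref{upper0} is at least $\frac{1-2s}{2\gamma}I_j$. Using \eqref{mass}, we arrive at
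\begin{equation}\label{upper}
 \limsup_{j\to\infty}I_j\le Ch\int_{\overline{B_{2\rho}}}w\di\nu .
\end{equation}

\emph{Step 3: lower bound for $I_j$.} If $x\in B_{\rho/2}$ and $|z-x|<h$, then $z\in B_\rho$ and $w(z)\ge\exp(-2)\,w(x)$. Therefore
\[
 I_j\ge c\int_{B_{\rho/2}}w\,f_j\,L_j,\qquad\text{where } L_j(x)=\int_{B_h(x)}\Gm(x-z)f_j(z)\di z .
\]
Put $t=c_1h^{2s}$, with $c_1$ from Lemma~\ref{lem:mean}, and take $h$ so small that $t\le1$. By that lemma and \eqref{belowone}, for large $j$,
\[
 L_j\ge u_j-1+\tfrac34t\quad\text{in }B_{\rho/2}.
\]
At the points where $u_j\ge1-t/4$ this gives $L_j\ge\frac t2u_j$, because
\[
 \Big(1-\frac t2\Big)\Big(1-\frac t4\Big)-1+\frac34t=\frac{t^2}8\ge0 .
\]
At the remaining points $L_j\ge0$, and $f_ju_j\le(1-t/4)^{p_j+1}=o(1)$. Consequently
\begin{equation}\label{lower}
 \liminf_{j\to\infty}I_j\ge c\,h^{2s}\int_{B_{\rho/2}}w\di\nu .
\end{equation}

\emph{Step 4: conclusion.} By compactness, there is $\delta>0$ such that $\varphi\le-2\delta$ on $\supp\nu\cap(\overline{B_{2\rho}}\setminus B_{\rho/2})$. The open set $B_{\rho/2}\cap\{\varphi>-\delta\}$ contains $\xi$, so it has positive $\nu$-measure. Thus
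\[
 \int_{\overline{B_{2\rho}}\setminus B_{\rho/2}}w\di\nu\le C\exp(-2\delta/h),\qquad\int_{B_{\rho/2}}w\di\nu\ge c\exp(-\delta/h).
\]
For small $h$, the integral in \eqref{upper} is then at most twice the integral in \eqref{lower}, which is positive. It follows that $c\,h^{2s}\le Ch$ for all small $h$. This is impossible because $2s<1$.
\end{proof}

\section{Proof of the main results}

\subsection{Large exponents in arbitrary domains}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the theorem fails, there are solutions for a sequence $p_j\to\infty$, and Section~4 provides the measure $\nu$. Let $S=\supp\nu$. Since $\Omega$ is connected, Proposition~\ref{prop:support} shows that $\partial S$ has a point in $\Omega$. Near that point we find $x_1\in\Omega\setminus S$ with $\dist(x_1,S)<d(x_1)$.

Let $\xi$ be a point of $S$ closest to $x_1$. Then $\xi\in\Omega$, and the closed ball having the segment $[x_1,\xi]$ as a diameter meets $S$ only at $\xi$. This contradicts Proposition~\ref{prop:touch}.
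\end{proof}

\subsection{Thin domains}

\begin{proof}[Proof of Theorem~\ref{thm:tubes}]
Let $X\in C_0^\infty(\R^n;\R^n)$ coincide with $\frac12\nabla\dist(\cdot,M)^2$ near $M$. On $M$ the matrix $DX$ is the orthogonal projection onto the normal space, so $\divr X=k$ there. The hypothesis on $p_1$ reads $k(p_1-1)/(p_1+1)>2s$. Hence \eqref{field} holds on a fixed compact neighbourhood $\K$ of $M$, with $b$ equal on $\K$ to a constant slightly larger than $1$.

For small $\eta$ we have $\Omega\subset\K$, and $X$ points outwards along $\partial\Omega$. By Proposition~\ref{prop:poh}, H\"older's inequality and \eqref{trace},
\[
 \|U\|\le C\|u\|_2\le C|\Omega|^{s/n}\|U\|,
\]
with $C$ independent of $\eta$ and of $p\ge p_1$. Since $|\Omega|\to0$ as $\eta\to0$, we get $u\equiv0$ for small $\eta$.
\end{proof}

\subsection{Symmetric domains}

\begin{proof}[Proof of Theorem~\ref{thm:existence}\textup{(i)}]
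Choose $\sigma$ with $k(p-1)/(p+1)<\sigma<\min\{2s,k\}$, and write $\bar x=(|x'|,x'')\in\R^k$. In $\Omega\times\Omega$ we have $G(x,z)\le C|x-z|^{\sigma-n}$. Integrating over the orbits, which are $(n-k)$-spheres with radii bounded above and below, we get for invariant $f$
\[
 |Gf(x)|\le C\int|\bar x-\bar z|^{\sigma-k}|f(z)|\di\bar z .
\]
By Young's inequality, on invariant functions $G$ maps $L^q$ to $L^r$ whenever $1/q-1/r<\sigma/k$. In particular $\int fGf\le C\|f\|_{r'}^2$ for some $r>p+1$. By duality, the invariant functions of $\Hs$ embed in $L^r$, and hence compactly in $L^{p+1}$.

So $\int u\,\As u$ attains its minimum among invariant functions with $\|u\|_{p+1}=1$. We may take the minimizer nonnegative, replacing $U$ by $|U|$. Since $G$ preserves invariance, a multiple of the minimizer satisfies $u=G(u^p)$. In particular it is positive. If $u\in L^q$ with $q\ge p+1$, then $u\in L^r$ whenever $1/r>p/q-\sigma/k$. This lowers $1/q$ by a fixed amount, since $(p-1)/q<\sigma/k$ uniformly. After finitely many steps, $u\in L^\infty$.
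\end{proof}

\section{The restricted fractional Laplacian in perforated domains}

In this last section we prove Theorem~\ref{thm:existence}(ii). We first choose a potential for which the equation has a nondegenerate solution, and then reproduce the potential by many small holes. Let $D$ be the unit ball, let $A$ be the restricted operator in $D$, and let $G$ be its Green operator.

Take $0\le\psi\in C_0^\infty(D)$, $\psi\not\equiv0$, and let $w=G\psi>0$. For $t>0$ put
\[
 u_0=tw,\qquad V=u_0^{p-1}-\psi/w .
\]
Then $Au_0+Vu_0=u_0^p$ and $V\in C(\overline D)$. For large $t$ we have $V>0$ in $D$. The linearized operator is
\begin{equation}\label{linearized}
 A+V-pu_0^{p-1}=A-\psi/w-(p-1)t^{p-1}w^{p-1}.
\end{equation}
Its kernels for different values of $t$ are orthogonal in $L^2(w^{p-1}\di x)$, so they are trivial for all but countably many $t$. We fix a large $t$ for which the kernel is trivial, and write $G_V=(A+V)^{-1}$.

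For small $\delta>0$, let $x_i$ run over the points of $\delta\mathbb Z^n$ with $|x_i|<1-\delta$. Let $K_i$ be the closed ball centred at $x_i$ whose equilibrium measure $\sigma_i$ has mass $\delta^nV(x_i)$. Recall from \cite[Ch.~II]{La} that $\sigma_i$ is absolutely continuous and satisfies $\Gm*\sigma_i=1$ on $K_i$, and that its mass is proportional to the $\gamma$-th power of the radius. The radii are therefore $O(\delta^{n/\gamma})=o(\delta)$. Hence
\[
 \Omega_\delta=D\setminus\bigcup_iK_i
\]
is a smooth domain. Let $G_\delta$ be its Green operator, regarded as an operator on functions in $D$.

\begin{lemma}\label{lem:homog}
Let $1<q,r<\infty$ with $1/q-1/r<2s/n$. Then $G_\delta\to G_V$ as $\delta\to0$, in the norm of operators from $L^q(D)$ to $L^r(D)$.
\end{lemma}

\begin{proof}
Let $f\in C(\overline D)$ and $v=G_Vf=G(f-Vv)\in C(\overline D)$. Define
\[
 \mu_\delta=\sum_iv(x_i)\sigma_i,\qquad v_\delta=G(f-\mu_\delta)=v+G(Vv-\mu_\delta).
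\]
The measures $\mu_\delta$ converge weakly to $Vv\di x$, so $v_\delta\to v$ in the sense of distributions.

Let $x\in K_j$. Since $H(x,z)\le C\delta^{-\gamma}$ for $z\in K_j$, we have $G\sigma_j(x)=1+O(\delta^{2s})$. The sum $\sum_{i\ne j}v(x_i)G\sigma_i(x)$ is a Riemann sum for $G(Vv)(x)$, and the error tends to zero uniformly in $j$ and $x$. Indeed, $G\le\Gm$, so the points within distance $\eta$ of $x$ contribute $O(\eta^{2s})$ to both. Away from the diagonal, $G$ is uniformly continuous. It follows that
\[
 v_\delta(x)=v(x)-v(x_j)+o(1)=o(1)\quad\text{uniformly on }\textstyle\bigcup_jK_j .
\]
The function $v_\delta-G_\delta f$ has finite energy, is $s$-harmonic in $\Omega_\delta$, vanishes outside $D$, and equals $v_\delta$ on the holes. By the maximum principle it tends to zero uniformly. Hence $G_\delta f\to G_Vf$ in the sense of distributions.

The operators $G_\delta$ are symmetric, and they map the unit ball of $L^2$ into a fixed compact subset of $L^2$. So $G_\delta f\to G_Vf$ strongly in $L^2$ for every $f\in L^2$. By symmetry and compactness, $G_\delta f_\delta\to G_Vf$ strongly whenever $f_\delta\rightharpoonup f$. Thus $G_\delta\to G_V$ in operator norm on $L^2$.

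Finally, the kernels of $G_\delta$ and $G_V$ lie between $0$ and $\Gm$. So these operators are uniformly bounded from $L^q$ to $L^r$ throughout the open range in the statement. The Riesz--Thorin theorem concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}\textup{(ii)}]
Fix $q>pn/(2s)$ with $q\geq 2$. On $L^q(D)$ consider the $C^1$ maps
\[
 T_\delta(u)=u-G_\delta(u_+^p),\qquad T(u)=u-G_V(u_+^p).
\]
By Lemma~\ref{lem:homog}, applied from $L^{q/p}$ to $L^q$, we have $T_\delta\to T$ in $C^1$ on bounded sets. Also $T(u_0)=0$. The derivative $T'(u_0)$ is a compact perturbation of the identity, and it is injective because \eqref{linearized} has trivial kernel. So it is invertible.

By the contraction mapping principle, for small $\delta$ the map $T_\delta$ has a zero $u_\delta$, with $u_\delta\to u_0$ in $L^q$. In particular $u_\delta\not\equiv0$. Then $u_\delta=G_\delta((u_\delta)_+^p)$ is positive in $\Omega_\delta$, and it is bounded because $q/p>n/(2s)$. It solves \eqref{problem} in $\Omega_\delta$.
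\end{proof}

\end{document}
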